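# Multiflows with a two-dimensional tight span are quarter-integral

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the weighted maximum multiflow problem has a half-integral optimal solution in every Eulerian graph whenever the tight span of the weight has dimension at most two. Every such weight therefore has fractionality at most 4. This bound is best possible and improves Hirai's bound of 24.

## 1. Introduction

Let $S$ be a finite set of terminals, and let $\mu:S\times S\to\mathbb R_{\ge0}$ be symmetric with zero diagonal. Let $G=(V,E)$ be an undirected multigraph with $S\subseteq V$. Integer capacities are represented by parallel edges. A *multiflow* gives nonnegative weights to paths between terminals, with total weight at most 1 on each edge. A unit of weight on an $s$–$t$ path earns $\mu(s,t)$, and we maximize the total earned.

The *fractionality* of $\mu$ is the least $k$ such that every $G$ has a $1/k$-integral optimal multiflow. The *tight span* $T_\mu$ is the set of minimal elements of
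$$\mathcal P_\mu=\{p\in\mathbb R^S: p(s)+p(t)\ge\mu(s,t)\text{ for all }s,t\in S\}.$$

**Previous results.**

- Let $\mu$ be the 0–1 weight of a commodity graph without isolated vertices. Karzanov [8] showed that finite fractionality requires property (P): any three distinct, pairwise intersecting maximal independent sets have equal pairwise intersections. He conjectured that under (P) the fractionality is 1, 2 or 4.
- Vanetik [11] states half-integrality for 0–1 weights with (P), and for one associated metric, when all non-terminals have even degree.
- Hirai [4], extending Karzanov's work on metrics [9], showed that (P) is equivalent to $\dim T_\mu\le2$. He also showed that rational weights with $\dim T_\mu\ge3$ have infinite fractionality.
- The best general bound we know of is Hirai's [6], following his work on $K_3+K_3$ [5]. If $\dim T_\mu\le2$, every Eulerian graph has a **1/12-integral** optimum, so the fractionality is at most **24**.
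- The commodity graph $K_2+K_3$ has fractionality 4 (Lomonosov [10]).

**Theorem 1.** *Suppose $\dim T_\mu\le2$.*

*(a) If every vertex of $G$ has even degree, there is a half-integral optimal multiflow.*

*(b) If $\mu$ is a metric, or a 0–1 weight with no zero row, it suffices that every non-terminal has even degree.*

Doubling all edges gives the sharp general bound.

**Corollary 2.** *If $\dim T_\mu\le2$, every graph has a quarter-integral optimal multiflow. Thus the fractionality of a rational weight is either infinite or at most 4.*

What is new is the optimal constant for all weights with $\dim T_\mu\le 2$, including all such metrics. The 0–1 statement of [11] is contained in (b). We do not use the argument of [11], whose reduction to denominator 4 by doubling edges does not appear to exclude odd denominators.

**Method.** We use the tight-span duality of Karzanov and Hirai [4, 9], Hirai's idea of splitting off while moving a dual solution forward [6], and submodularity on polar spaces [7]. The facts needed from these sources are proved below.

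The main new step concerns a vertex that cannot be split off. We split it anyway and attach two artificial loops. This preserves a parity that a fractional connecting edge would destroy. In the doubled graph the loops are later replaced by real connections.

Besides LP duality and ordinary flow theory, we use one external result.

**Lomonosov–Frank theorem** ([3]; see [1, Theorem 1.1]). *In a digraph with unit capacities in which every non-terminal has equal in- and out-degree, the maximum fractional packing of directed paths between distinct terminals is attained by an integral packing.*

Sections 2–6 prove a combinatorial splitting theorem. Sections 7–8 deduce Theorem 1.

## 2. Quadrangle networks

A *quadrangle* is a point–line geometry in which two points lie on at most one line, and each point off a line $L$ is collinear with exactly one point of $L$. In particular there are no triangles. We require countably infinitely many points on each line and lines through each point. Two non-collinear points, or two disjoint lines, are *opposite*.

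Let $X$ consist of the points, the lines and an element $0$. Order it by $0<L<F$ whenever the point $F$ lies on the line $L$. The rank $|y|$ is 1 for lines and 2 for points, and $|0|=0$. Distance in the Hasse diagram is $d(y,z)=|y|+|z|-2|y\wedge z|$. Put
$$h_\alpha(y)=d(y,\alpha)-|\alpha|=|y|-2|y\wedge\alpha|.$$
On an interval $[0,A]$ we have $h_\alpha=h_{\alpha\wedge A}$.

If $y$ is a point, or a line meeting $L$ in one point, let $\pi_Ly$ be the point of $L$ nearest to $y$. Otherwise $\pi_Ly$ is undefined.

Two elements are *compatible* if they have a common upper bound. Define $y\sqcup z$ to be:

- their join, if they are compatible;
- $0$, if they are opposite;
- their common line, if they are distinct collinear points;
- the line through $F$ meeting $L$, if they are a point $F$ and a line $L$ not through $F$.

A function on a product of such posets is *submodular* if $f(y)+f(z)\ge f(y\wedge z)+f(y\sqcup z)$. Minimizing out a variable over a set closed under both operations preserves submodularity. Intervals and the sets $\{y\ge A\}$ are closed in this sense.

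A *network* is a finite multigraph whose vertices are assigned to *sites*. Each site has a quadrangle, and each vertex has a variable in the poset $X$ of its site. There are three kinds of edges.

- A *terminal edge* has one end and a point label $\lambda$. Its cost is $h_\lambda(y)$.
- A *plain edge* has both ends at one site. Its cost is $d(y,z)$.
- A *link* has a line $L$ at one end, a line $M$ at the other, and a bijection $\theta$ between their points. Put $\theta L=M$. Its cost is
$$\varphi_{L,M,\theta}(y,z)=\min_{\omega\ge L}\big(d(y,\omega)+d(\theta\omega,z)\big)-2=h_L(y)+h_M(z)-2[\theta\pi_Ly=\pi_Mz].\tag{1}$$
The bracket is 1 if both sides are defined and equal, and 0 otherwise.

Each cost vanishes at $0$ and changes by exactly 1 when one argument moves one step in the Hasse diagram.

**Lemma 3.** *All edge costs are submodular. If $f$ is submodular, $f(\sigma)=0$, and $f\ge0$ on all vectors comparable with $\sigma$, then $f\ge0$. The latter also holds within an interval $[0,\sigma']$ containing $\sigma$.*

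*Proof.* For $d$, by the triangle inequality it suffices to show that a step in $y$ moves $(y\wedge z,y\sqcup z)$ by one step. The step $0<L$ changes $(0,z)$ to $(L,z)$ if $z\ge L$. Otherwise it gives $(0,L\sqcup z)$, and $L\sqcup z$ is adjacent to $z$. For the step $L<F$, the case $z\le F$ is immediate. The other cases are:

| $z$ | $y=L$ | $y=F$ |
|---|---|---|
| line meeting $L$ in $P\ne F$ | $(0,P)$ | $(0,L)$ |
| line opposite $L$ | $(0,0)$ | $(0,\text{a line})$ |
| another point of $L$ | $(L,z)$ | $(L,L)$ |
| point joined to $F$ by $N\ne L$ | $(0,N)$ | $(N,N)$ |
| point opposite $F$ | $(0,\text{a line})$ | $(0,0)$ |

Submodularity of $h_\lambda$ and $\varphi$ follows. For the second claim, $f(\tau)\ge f(\tau\sqcup\sigma)\ge f((\tau\sqcup\sigma)\sqcup\sigma)$, and the last vector is at least $\sigma$. ∎

A network is *stable* if its total cost is always nonnegative. To *split it into trails* is to pair the half-edges at each vertex and give each pair, called a *node*, its own variable. Each trail is closed or has a terminal edge at both ends. The split network is stable exactly when each trail is stable.

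A *segment* of a trail is a maximal stretch of plain edges, possibly a single node. Consider a segment between two links, whose lines there are $M$ and $L$. Stability forces $M\ne L$. The segment is *straight* if these lines are opposite, and *bent* if they meet. A trail or subtrail is *straight* if it has a link, no terminal edge and no bent segment. The *reduced cost* of a subtrail is its minimum cost as a function of its free end nodes.

To *propagate* a point $\lambda$ through a link $(L,M,\theta)$, replace it by $\theta\pi_L\lambda$. Propagation *fails* if $\lambda$ lies on $L$.

**Lemma 4.**

1. *A bent segment with $M\cap L=c$ can be cut without changing reduced costs. Attach to the $M$-end a terminal edge labelled by any point of $L-c$, and to the $L$-end one labelled by any point of $M-c$.*
2. *A trail with terminal edges is stable exactly when its first label propagates without failure to a point opposite its last label.*
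3. *In a stable trail, a subtrail with a terminal edge and one free end has reduced cost $h_\lambda$ for some point $\lambda$. A subtrail with two free ends has reduced cost $d$ if it has no link, $\varphi_{K,K',g}$ if it is straight, and $h_\lambda(y)+h_{\lambda'}(z)$ for points $\lambda,\lambda'$ otherwise. Here the* end lines *$K,K'$ are the outer lines of its first and last links.*

*Proof.* Use the first formula in (1) and the following identities, for $\omega\ge L$ and $\omega'\ge M$.

- If $\lambda$ is a point off $L$, then $d(\lambda,\omega)=2+d(\pi_L\lambda,\omega)$.
- If $L,M$ are opposite, then $d(\omega',\omega)=2+d(\pi_L\omega',\omega)$, reading $\pi_LM$ as $L$.
- If $L,M$ meet in $c$, then $d(\omega',\omega)=d(\omega',c)+d(c,\omega)$.

The first shows that $\min_y(h_\lambda(y)+\varphi(y,z))=h_{\theta\pi_L\lambda}(z)$ for $\lambda$ off $L$. For $\lambda$ on $L$ the minimum is $h_{\theta\lambda}(z)-2$. The second composes two links across a straight segment. The first and third give part 1. The other assertions follow by induction along the trail. ∎

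Give each site a real *height*. A line at a site is *down* if it is the line, at that site, of a link whose other end is at no greater height. We assume:

**(H)** No two down lines at a site are opposite.

**Theorem 5.** *Let $\mathcal N$ be a stable network satisfying (H), and let $\sigma_0$ have cost zero. Suppose every vertex $v$ for which $\sigma_0(v)$ is not a point has degree 2 or 4. Then the network $2\mathcal N$, with every edge doubled, splits into stable trails.*

## 3. Splitting on one level

Call an interval $[0,F]$, with $F$ a point, a *diamond*. In a *level problem*, each vertex ranges over a singleton, a two-element chain or a diamond, and vertices of the last two kinds have even degree. Edge costs are submodular and change by exactly 1 at each step. The total cost is minimized at both the bottom and the top vector. We normalize this minimum to 0, so that the total cost is always even.

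A *solution* consists of a pairing of the half-edges at each diamond vertex, and signs $\epsilon_e=\pm1$ on the half-edges at each chain vertex, summing to zero at that vertex. Give each pair its own variable, and each signed half-edge its own variable $y_e\in\{0,1\}$. We require
$$\text{cost}+\sum\epsilon_ey_e\ge0.$$
Any pairing of opposite signs then keeps the cost nonnegative.

We use the following *wire gadget* to replace a vertex of even degree $n\ge6$. Take $n$ paths of plain edges, one starting with each half-edge. Any two paths share exactly one vertex, and every vertex is on exactly two paths. Join the last vertices of the paths in pairs. All new vertices have degree 4. Any integral or fractional pairing of the original half-edges can be routed through the gadget, by changing paths at their common vertex.

A *fork* is one of the three partitions of four objects into two pairs.

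**Lemma 6.** *Every level problem has a solution.*

*Proof.* **Reduction to degree 4.** Let $z_1,\dots,z_n$ lie in the interval, with $n$ even, and let $y$ minimize $\sum d(z_i,y)$. We claim that the $z_i$ can be paired so that $y$ lies on a shortest path between each pair. This is clear for a chain. For a diamond, let $n_\alpha$ count the occurrences of $\alpha$. By symmetry there are two cases.

- If $y=0$, then $n_F\le n_0$, and $n_K+n_F\le n/2$ for each line $K$. Pair each $F$ with a $0$, and pair the rest avoiding equal lines.
- If $y$ is a line $K$ and other lines occur $m$ times, then $|n_0-n_F|+m\le n_K$. Pair $0$'s with $F$'s as far as possible, and the rest with $K$'s.

So the gadget with entry values $z_i$ costs at least $\sum d(z_i,y)$, and inserting it preserves nonnegativity. A splitting of the gadget contracts to a pairing at the original vertex.

**Splitting a vertex of degree 4.** Let $g(y_1,\dots,y_4)$ be the minimum cost when its half-edges get separate values. This function is submodular and 1-Lipschitz. A fork is *obstructed* if $g\le-2$ at some vector constant on both of its pairs. We must find an unobstructed fork.

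On a chain at most one fork is obstructed, because
$$g(1,1,0,0)+g(1,0,1,0)\ge g(1,0,0,0)+g(1,1,1,0)\ge-2.$$
On a diamond with $g(K,K,K,K)=0$ for some line $K$, apply this to $[0,K]$ and $[K,F]$, and use Lemma 3.

Otherwise $g(K,K,K,K)\ge2$ for all lines $K$. The two values of an obstruction are then $\{0,F\}$ or two distinct lines. Suppose all three forks are obstructed. Two obstructions are of the same kind. If both consist of lines, they use the same two lines, since otherwise their meet and join each have $g\ge-1$. After renumbering, their meet and join are therefore $(A,0,0,B)$ and $(A,F,F,B)$, where $\{A,B\}$ is their common pair of values. Both have $g=-2$.

Write the third obstruction as $(C,D,D,C)$. Two applications of submodularity give
$$-6\ge g(C\wedge A,0,0,C\wedge B)+g(A,D,D,B)+g(C\vee A,F,F,C\vee B).$$
If $C\in\{0,F\}$, the right side is $-4$. If $C,D$ are lines, its terms are at least $-1,-2,-1$. Both are contradictions.

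**Signs.** We can now split every non-singleton vertex into nodes. At a chain node, define $g(y_1,y_2)$ as above. Then $g(1,0)$ and $g(0,1)$ are $\pm1$ and have nonnegative sum. Hence $g+\epsilon(y_1-y_2)\ge0$ for some sign $\epsilon$. Detach the two half-edges, add the linear terms as one-ended edges, and continue. ∎

## 4. Raising the zero-cost vector

We begin the proof of Theorem 5. Insert a plain edge into every half-edge of $\mathcal N$, and give each new vertex the site and $\sigma_0$-value of the adjacent old vertex. This preserves the hypotheses. Double all edges, and call the two copies of an edge a *twin pair*. In this section $\Phi$ is half the total cost.

A *loop with line $M$* is a link $(M,M,\mathrm{id})$ with both ends at one vertex. We will add loops, but "down" always refers to the original links. At a vertex with value $y$, a loop has nonnegative cost unless $y\ge M$. It costs 2 if $y$ is a line opposite $M$ or a point off $M$.

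We modify the network while building a chain $0=\sigma_{-1}\le\sigma_0\le\dots\le\sigma_n=\sigma$. A vertex is *frozen* if its $\sigma$-value is a point. We maintain:

- **(I1)** $\Phi(\sigma_i)=0$ for all $i$, and each level $[\sigma_{i-1},\sigma_i]$ has a chosen solution.
- **(I2)** $\Phi\ge0$ above $\sigma$.
- **(I3)** Each unfrozen vertex has two or four twin pairs. It has no other edge, except that a vertex with two twin pairs may have a loop whose line is opposite its value. Every edge outside the twin pairs is a loop or a plain edge between opposite points.

These hold initially by Lemma 6. By (I3), $\Phi$ is even above $\sigma$. Whenever we append a vector to the chain, we solve the new level by Lemma 6, with one refinement given in Lemma 8.

**Step 0.** While some $\tau>\sigma$ has $\Phi(\tau)=0$, append it.

Now $\Phi\ge2$ strictly above $\sigma$. Call an unfrozen vertex with four twin pairs *open*. Choose an open vertex $v$ whose value is a line, if there is one. Otherwise choose an open vertex **of least height**.

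Let $f(y_1,\dots,y_4)$ be the minimum of $\Phi$ above $\sigma$ when the twin pairs at $v$ get separate values. It is submodular and 1-Lipschitz. Splitting along a fork replaces $v$ by vertices $x,x'$, which inherit its values in the chain. Write $f(A,B)$ for the value of $f$ with $A$ at $x$ and $B$ at $x'$. This value is even. We call $(A,B)$ an *obstruction* if it is negative.

**Step 1: $\sigma(v)$ is a line.** In the level where $v$ rose, the signs on each twin pair at $v$ sum to $0$ or $\pm2$. Split along a fork for which the signs balance at both $x$ and $x'$. If it has no obstruction, we are done.

Otherwise, since $f(Y,Y)\ge2$ for points $Y$, every obstruction consists of two distinct points and has value $-2$. Join $x,x'$ by a twin pair of plain edges. This restores $\Phi\ge0$, and we append a vector attaining the obstruction. In the old level, give the two new edges the signs $(+,-)$ and $(-,+)$.

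**Step 2: $\sigma(v)=0$, and some fork has no compatible obstruction.** Split along this fork. If it has no obstruction, we are done. Otherwise note that $f(A,B)\ge-2\min(|A|,|B|)$, and that $f(A,B)\ge-2$ for collinear points. Hence $f+d\ge0$.

If some obstruction consists of two points with $f(A,B)=-d(A,B)$, join $x,x'$ by a twin pair of plain edges and append a vector attaining it.

If not, all obstructions have value $-2$, and none consists of collinear points. Choose a minimal obstruction $(A,B)$, attained by $\sigma'$. There are opposite lines $L\le A$ and $M\le B$. Add a loop with line $M$ at $x$ and a loop with line $L$ at $x'$, and append $\sigma'$.

Above $\sigma'$ the loops contribute exactly 2 to $\Phi$, so (I2) holds. On $[\sigma,\sigma']$ they have nonnegative cost, so minimality gives $\Phi\ge0$ there.

We call this pair of loops a *junction* $J$, and write $\sigma_J^-=\sigma$ and $\sigma_J=\sigma'$. The junction and its loops are *special* if $A$ and $B$ are both points. Junctions are created in nondecreasing order of height.

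**Step 3: $\sigma(v)=0$, and every fork has a compatible obstruction.**

**Lemma 7.** *In this case two neighbours $p,p'$ of $v$ have opposite points $P,P'$ as their $\sigma$-values.*

*Proof.* We have
$$f(y)\ge-\sum|y_i|,\qquad f(y)\ge2-\sum d(y_i,Y)\quad\text{for }Y\ne0.\tag{2}$$
So a compatible obstruction consists of a point and $0$, or of two distinct meeting lines. Two forks have obstructions of the same kind. Their images under $\wedge$ and $\sqcup$ have $f$-values summing to at most $-4$.

Suppose they are $(F,F,0,0)$ and $(F',0,F',0)$. The images are $(F\wedge F',0,0,0)$ and $(F\sqcup F',F,F',0)$. If $F,F'$ are equal or collinear, (2) bounds the sum below by $-2$. Hence they are opposite, and $f(0,F,F',0)=-4$.

Suppose they are $(L,L,L',L')$ and $(K,K',K,K')$, with $F=L\cap L'$ and $F'=K\cap K'$. If $F=F'$ and the vectors agree in $r\le2$ places, (2) bounds the sum below by $2-2r$. If $F,F'$ are distinct points of a line $N$, the images are, up to symmetry, one of the following:

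- $(N,0,0,0)$ and $(N,F',F,0)$;
- $0$ and $(F',F',0,0)$;
- $0$ and $0$.

Each sum is at least $-2$. So $F,F'$ are opposite, and the $\wedge$-image is $0$. Each line through one of them meets only one line through the other. The $\sqcup$-image must therefore have two points as its only nonzero entries, and value $-4$. These points lie on different lines through $F$ and differ from $F$, so they are opposite.

In either case $f=-4$ at a vector with entries $P,P',0,0$, where $P,P'$ are opposite. Returning those two entries to $0$ costs at most 4. It therefore costs exactly 4 and produces $\sigma$. The edges at $v$ are plain, so the two neighbours have values $P$ and $P'$. ∎

Replace one copy of $pv$ and one copy of $p'v$ by a plain edge $pp'$. Earlier levels are unaffected. Above $\sigma$, this lowers $\Phi(\tau)$ by
$$w(\tau(v))=\tfrac12\big(d(P,\tau(v))+d(\tau(v),P')-4\big)\in\{0,1,2\}.$$
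As $w(0)=0$, the new function is nonnegative.

The fork pairing $p$ with $p'$ has an obstruction. So for some $\tau$ the old function satisfies $\Phi(\tau)<2w(\tau(v))$. This forces $\Phi(\tau)=w(\tau(v))=2$, and $\tau(v)$ is a point opposite $P$ and $P'$. Append $\tau$.

Each of Steps 1–3 removes an open vertex. We return to Step 0 after each, so the process terminates.

**The level of a special junction.** Let $A=F$ and $B=F'$. On $[0,F]$, a loop with line $M$ satisfies
$$\varphi(y,z)\ge h_N(y)+h_0(z),$$
with equality when $y=z$. Here $N$ is the line through $F$ meeting $M$. To solve the level, replace the loop by two one-ended edges with costs $h_N$ and $h_0$. Do the same at $x'$, with a line $N'$ through $F'$.

**Lemma 8.** *We can choose the opposite lines $L\le F$, $M\le F'$ and the solution so that it remains a solution for every $N\ne L$ and $N'\ne M$.*

*Proof.* Divide the network into two parts, each with one edge from every twin pair. Put the new edges at $x$ and all old untwinned edges in the first part, and the new edges at $x'$ in the second. By minimality of the obstruction, each part is a level problem, for any $N$ and $N'$.

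Solve the first part with an arbitrary $N$. Let $g(y)$ be its minimum, including signs but omitting $h_N$, when the node carrying $h_N$ has value $y$. Then $g(0)=g(F)=0$, and $g=\pm1$ on lines. By submodularity at most one line has value $-1$. So $g\ge h_L$ for some line $L$, and the solution works for every $N\ne L$.

Solve the second part with $N'$ the line through $F'$ meeting $L$. The same argument gives a line $M$, which we can take different from $N'$. It is then opposite $L$. ∎

**Rings.** At termination, every unfrozen vertex has two twin pairs. Raising it one step increases the cost of both, since otherwise Step 0 would apply.

Consequently, a vertex of value $0$ has only plain edges, all leading to vertices of value $0$. A vertex whose value is a line has no terminal edge and no frozen neighbour, because such an edge costs $h_\lambda$ plus a constant for some point $\lambda$. The line of each link end at that vertex is equal or opposite to its value.

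Thus each component is entirely frozen or is a *ring*: an unfrozen cycle of twin pairs, possibly with loops. By (I1) and Lemma 3, each component has nonnegative cost on $[0,\sigma]$ and zero cost at every $\sigma_i$.

A *twin end* is the pair of half-edges of a twin pair at a vertex, or the two ends of a loop. A closed trail is *doubled* if it consists of a loop, a loop-free walk, a second loop, and the twin walk back. It is *bad* if it is straight, contains a loop, and is not doubled.

Every ring splits into stable trails that are not bad. This is trivial if its values are $0$. Otherwise regard its variables on $[0,\sigma]$ as 0–1 variables. Plain edges between equal lines cost $|y-z|$, and all other edges cost $\pm y\pm z$.

The cost is nonnegative and vanishes at the top. By the integral flow theorem, we can therefore replace the cost $|y-z|$ on each twin pair by $0$ or $\pm(y-z)$ so that all linear terms cancel. Turn each pair assigned $0$ into a two-edge closed trail. At each vertex, join the remaining twin ends in pairs of opposite sign.

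The resulting cost is nonnegative below $\sigma$. Above $\sigma$ no edge cost decreases, since raising one end adds 1 and raising the other subtracts at most 1. Lemma 3 gives stability. Every resulting trail with a loop is doubled.

## 5. Routing the frozen components

Call a plain edge *inner* if its ends have the same $\sigma$-value, and call all other edges *outer*. A *cluster* is a component of the graph of inner edges.

Consider an outer edge on $[0,\sigma]$. It is *flexible* if it is a link whose bracket in (1) equals 1 at $\sigma$, or a plain edge between distinct collinear points. Every other outer edge costs $h_\alpha(y)+h_\beta(z)$, or just $h_\alpha(y)$. The elements $\alpha,\beta$ of the respective diamonds are the *types* of its ends.

An end of a flexible edge, at a vertex of value $F$, is of one of two kinds.

| Kind | Description | Lower type | Upper type |
|---|---|---|---|
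| $(+,K)$ | link end whose line $K$ passes through $F$ | $K$ | $F$ |
| $(-,N)$ | link end whose line misses $F$ and meets $N\le F$; or end of a plain edge between points of $N$ | $0$ | $N$ |

A *state* of a flexible edge gives one end its upper type and the other its lower type. At each end, $h_{\rm upper}=h_{\rm lower}-2\chi$ for a monotone 0–1 function $\chi$. The cost of the edge is the sum of the two lower functions minus $2\min(\chi,\chi')$. It is therefore the maximum of $h_\alpha(y)+h_\beta(z)$ over the two states. Loops are flexible, with two $-$ ends.

Given a splitting into trails, a *passage* is a stretch of inner edges, possibly a single node, between two outer half-edges. A *routing* is a splitting together with states such that the end types of each passage are $\{0,F\}$ or two distinct lines.

Give a passage with end types $\alpha,\beta$ the cost
$$h_\alpha(y_1)+\sum d(y_i,y_{i+1})+h_\beta(y_k).$$
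In a routing this is nonnegative. Hence the trails of a routing are stable, by Lemma 3. Moreover, each trail and each passage has cost zero at every $\sigma_i$.

Conversely, **any splitting with nonnegative cost on $[0,\sigma]$ extends to a routing.** Fix the states one edge at a time. If both states of an edge gave a negative total, parity would give vectors $\tau,\tau'$ at which $(\chi,\chi')$ is $(1,0)$ and $(0,1)$, and at which the total in the first state is $-2$ and $0$. At their meet and join we have $\chi=\chi'$, so that total is nonnegative. This contradicts submodularity. Once all states are fixed, every passage has nonnegative cost that vanishes at the top. This forces the required types.

The *far type* of a loop is the type at the other end of the passage starting at its upper end. It is a line opposite the loop's line. A routing is *consistent* if, in each special junction, the line of each loop is the far type of the other.

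**A consistent routing exists.** At a vertex that rose from $0$ to a point in one level, use that level's pairing. At a vertex that rose in two levels, each half-edge has two signs, and both sums vanish. Pair $(+,+)$ with $(-,-)$ and $(+,-)$ with $(-,+)$.

The cost is nonnegative on every level, hence on $[0,\sigma]$ by Lemma 3. This holds with the special loops replaced as in Lemma 8, for every $N\ne L$. The half-edge at the far end of the passage from $h_N$ has only one possible line type. That type differs from every $N\ne L$, so it is $L$. The same holds at $x'$.

**Restoring consistency.** We allow the lines of special loops to change. Suppose a change of routing alters the far type of at most one loop in each special junction. Give the partner loop that new far type as its line. This line is opposite the partner's own far type, so we still have a routing. Costs at the $\sigma_i$ are unchanged.

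No other special loop's far type is affected, because a passage with line types cannot join two special loops. Loops of one junction lie in different clusters. For different junctions, some $\sigma_i$ gives the two ends the values $F$ and $0$, which would make the passage cost positive.

The next lemma is where heights are used.

**Lemma 9.** *Consider a stable splitting with zero cost at $\sigma_J^-$. Let $W$ be a straight subtrail whose ends are nodes carrying the loops of $J$. If all loops in $W$ belong to earlier junctions, both end lines of $W$ are down.*

*Proof.* The ends of $W$ have value $0$ in $\sigma_J^-$, and this vector minimizes the cost of $W$ with its ends fixed.

Suppose the first link is a loop with line $K$, at a vertex of value $Y$. For every $\omega\ge K$,
$$d(0,Y)+d(Y,\omega)\ge3>d(0,\omega).$$
Setting the first segment to $0$ would then lower the cost. So the first link is an original link.

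If its end line is not down, $W$ reaches a site higher than $J$. A highest segment of $W$ then lies between two original links, since earlier junctions are no higher than $J$. Their lines there are down and opposite, contrary to (H). The other end is symmetric. ∎

**Lemma 10.** *There is a consistent routing with no bad trail.*

*Proof.* Among all consistent routings and choices of special loop lines:

1. maximize the number of passages with two $+$ ends;
2. subject to this, minimize the number of closed trails that contain a loop and are not doubled;
3. subject to this, minimize the number of closed trails.

Suppose $Z$ is bad.

*Structure of $Z$.* By (1), its cost is the minimum, over the auxiliary elements $\omega$, of a sum over segments. Each term is the length of a walk $\omega,y_1,\dots,y_k,\omega'$ minus 2, where $\omega,\omega'$ lie above opposite lines. At each $\sigma_i$ all these walks have length 2. Either all the $\omega$'s are lines and no node has a point value, or all are points and no node has value $0$.

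At $\sigma$, the nodes of each segment therefore take the value $\omega$ and then the collinear value $\omega'$, possibly omitting one of them. Thus all outer edges of $Z$ are flexible, and each passage joins $(+,K)$ to $(-,N)$ with $K\ne N$. Reversing all states on $Z$ gives another routing. It exchanges the types $(F,0)$ and $(K,N)$ on every passage of $Z$.

*$Z$ has at most one special loop.* Suppose it contains a loop of a special junction $J$. The dichotomy at $\sigma_J$ excludes loops of later junctions. So two special loops on $Z$ would belong to the same junction. Deleting them would leave straight subtrails whose end lines include both far types. These are opposite, contrary to Lemma 9 and (H). We may therefore reverse the states on $Z$ and restore consistency.

*$Z$ shares no vertex with another trail.* Otherwise, reverse its states if necessary so that the two passages through that vertex both have types $\{0,F\}$ or both have line types. One of the two ways of reconnecting them gives valid passages. If the other trail has only inner edges, simply insert it.

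This merges the trails and loses no passage with two $+$ ends. It changes only one cluster, so consistency can be restored. The second quantity does not increase and the third decreases, a contradiction.

*Rerouting $Z$.* We now know that $Z$ is a whole component. By (I3) it consists of twin pairs and loops. Give twin outer edges opposite states. Every outer twin end then has one half-edge of line type and one of type $F$ or $0$.

In each cluster, direct the old passages from $+$ to $-$. Call an inner twin pair *mixed* if its edges get opposite directions. Form a digraph as follows.

- Use one arc for each unmixed pair, and two opposite arcs for each mixed pair.
- Add a terminal for each line that occurs in a kind.
- For each twin end $(+,K)$, add an arc from $K$ to its vertex. For each twin end $(-,N)$, add an arc from its vertex to $N$.

Non-terminals are balanced. The old passages, with weight $1/2$, join distinct terminals and saturate all terminal arcs. By the Lomonosov–Frank theorem, some arc-disjoint paths do the same. Choose them with the fewest arcs, and use them as passages between the half-edges of line type.

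If no mixed pair has both arcs used, join the half-edges of types $F$ and $0$ along the twins of these paths.

Otherwise, two paths $K\to N$ and $K'\to N'$ use opposite arcs of a mixed pair. Exchanging their tails would save arcs, so $K=N'$ or $K'=N$. In either case $K\ne K'$ and $N\ne N'$. Reconnect them as passages $K$–$K'$ and $N$–$N'$. The spare copies of the unmixed pairs form a flow from the type $F$ half-edges to the type $0$ half-edges. Decompose it to obtain the remaining passages.

In both cases the unused inner edges have even degrees and form closed trails. Restore consistency. If the second case occurs in some cluster, we have gained a passage with two $+$ ends. If it never occurs, every trail with a loop in this component is doubled. Both outcomes contradict our choice. ∎

## 6. Removing the loops

Take the routing of Lemma 10 together with the splitting of the rings.

Let $J$ be a junction, with $A=\sigma_J(x)$ and $B=\sigma_J(x')$. We define the *axis* $L$ at $x$, and a *mark* for each of the two nodes carrying its loop.

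- If $A$ is a line, put $L=A$ and mark both nodes $L$.
- If $A$ is a point, let $L$ be the far type. Mark the upper node $L$ and the lower node $A$.

Define the axis $M$ and the marks at $x'$ in the same way. By construction and consistency, $L$ and $M$ are opposite. The line of the loop at $x$ is opposite $L$, and it equals $M$ if $A$ is a point. The symmetric statements hold at $x'$.

Let $\alpha_i$ be the four marks and $y_i$ the values of the marked nodes. For vectors at most $\sigma_J$,
$$\text{cost without the loops of }J\ \ge\ \sum_{i=1}^4h_{\alpha_i}(y_i),\tag{3}$$
with equality at $\sigma_J$, where both sides are $-4$. Indeed, if $A$ is a line, its loop costs exactly $-h_L(y_1)-h_L(y_2)$. If $A$ is a point, the two passages at its loop, without the loop's terms, cost at least $h_L(y_1)$ and $h_A(y_2)$. All remaining passages and rings have nonnegative cost.

We remove the junctions in reverse order of creation. For each, we delete its loops and add two plain edges matching its two nodes at $x$ with its two nodes at $x'$. This does not affect (3) or the zero-cost vectors of an earlier junction, where all four nodes have value $0$.

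**Lemma 11.** *One of the two matchings keeps all trails stable and creates no bad trail.*

*Proof.* Deleting the loops of the latest remaining junction $J$ cuts the trails through them into *pieces*.

Suppose the ends of a piece have values at most their $\sigma_J$-values. Replacing a vector $\tau$ on the piece by $\tau\wedge\sigma_J$ does not increase its cost. This follows from submodularity, since $\tau\sqcup\sigma_J$ has the same end values as the minimizer $\sigma_J$. So (3) holds for the reduced cost of each piece separately, with equality at $\sigma_J$.

We also use the following observation, proved by evaluating at $A$ and at $\beta$:
$$\alpha,\beta\le A,\quad h_\beta\ge h_\alpha\text{ on }[0,A],\quad h_\beta(A)=h_\alpha(A)\quad\Longrightarrow\quad\alpha=\beta.\tag{4}$$

*Pieces that are not straight.* No piece has reduced cost $d$. At $\sigma_J$, the right side of (3) for such a piece is $-2$ if its ends are on the same side, and is at most 0 otherwise. The distance is respectively 0 and positive.

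By Lemma 4, a piece that is not straight therefore supplies a point label at each free end. By (4), labels at $x$ lie on $L$ and labels at $x'$ lie on $M$. A node marked by a point has that point as its label. Two labels on the same side are distinct, by stability with the loop in place.

If no piece is straight, we have labels $s_1\ne s_2$ on $L$ and $t_1\ne t_2$ on $M$. Collinearity is a bijection between $L$ and $M$. So one matching pairs opposite points, and it gives stable trails.

*Straight pieces.* Let $\varphi_{K,K',g}$ be the reduced cost of a straight piece. Let its ends have marks $\alpha,\beta$ and $\sigma_J$-values $C,D$. Setting one end to $0$ gives $h_K\ge h_\alpha$ on $[0,C]$, and $h_{K'}\ge h_\beta$ on $[0,D]$.

The differences $h_K(C)-h_\alpha(C)$ and $h_{K'}(D)-h_\beta(D)$ are even and nonnegative. Their sum is twice the bracket in (1). So one of them, say the first, is zero. By (4), $K=\alpha$ is the axis on that side.

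If the second is also zero, $K'=\beta$ is the axis on its side. Otherwise the bracket is 1, so $C$ is a point and $\varphi(C,z)=h_{g(C)}(z)$. Then (4) gives
$$g(C)\wedge D=\beta.\tag{5}$$

All end lines are down by Lemma 9, and $L,M$ are not both down. By symmetry, assume that $L$ is down. Every straight piece then has an end at $x$ with mark and end line $L$. Let $K'$ be its other end line.

**Case 1: a straight piece has both ends at $x$.** The nodes at $x'$ have distinct labels $t_1,t_2$ on $M$.

If $K'$ is opposite the line of the deleted loop, the piece and that loop formed a straight closed trail. This trail was not bad, so it was doubled. Hence $K'=L$ and $g$ is the identity. Either matching works, since $\pi_Lt_1\ne\pi_Lt_2$.

Otherwise $K'\ne L$. So $A$ is a point, $g(A)=A$ by (5), and the loop's line is $M$. The line $K'$ passes through $A$ and meets $M$ in a point $c$. Attaching $t$ at the $L$-end and $t'$ at the $K'$-end is stable if
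$$t'\ne c\quad\text{and}\quad g(\pi_Lt)\ne c.$$
The second condition excludes a single point $t$ of $M$. That point is not $c$, because $g(\pi_Lc)=A$. Hence one ordering of $t_1,t_2$ works.

**Case 2: a straight piece $W$ joins $x$ to $x'$.** Here $K'\ne M$, so $A$ is a point. Only one node at $x$ is marked $L$, so $W$ is the only straight piece. The other node at $x$ has label $A$, and the other node at $x'$ has a label $t$ on $M$.

By (5), $t'=g(A)$ lies on $M$. Also $t'\ne t$: otherwise, giving the marked nodes at $x$ the value $A$ and those at $x'$ the value $t'$ would give the old network reduced cost $-2$. Both $L$ and $K'$ are down, so they meet, necessarily in $c=\pi_Lt'$.

By Lemma 4, the two matchings behave as follows.

- Joining $A$ to $t$ and closing $W$ is stable if $A\ne\pi_Lt$ and $g(c)\ne c$.
- Attaching $t$ at the $L$-end and $A$ at the $K'$-end is stable if $A\ne c$ and $g(\pi_Lt)\ne c$.

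We know that $\pi_Lt\ne c$ and $g(A)\ne c$. If $A=\pi_Lt$, the second matching therefore works. If $g(c)=c$, it works because $g$ is injective. In all other cases the first works.

In every case, each new trail contains a terminal edge or a bent segment, so it is not bad. ∎

After all junctions are removed, expand each edge $pp'$ from Step 3 into its two original edges. Contract all the plain edges that we inserted. Both operations preserve stability, and the result is a splitting of $2\mathcal N$. This proves Theorem 5. ∎

## 7. From tight spans to quadrangle networks

Write $T=T_\mu$ and $\mathcal P=\mathcal P_\mu$, and use the maximum norm. Successively lowering each coordinate as far as possible defines a nonexpansive retraction $r:\mathcal P\to T$ with $r(p)\le p$ (Dress [2]).

We allow $G$ to have *stubs*: unit-capacity half-edges labelled by terminals. Flow paths then run from stub to stub. By LP duality, the optimum is the minimum of
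$$D(\rho)=\sum_{uv\in E}\|\rho(u)-\rho(v)\|+\sum_{\text{stubs }(v,s)}\rho(v)(s)$$
over *potentials* $\rho:V\to\mathcal P$. One obtains $\rho(v)(s)$ as the dual distance from $v$ to the outer ends of the $s$-stubs, truncated at $\max\mu$. The terms of $D$ are the *lengths* of the edges and stubs.

The function $D$ is convex, and $r$ increases no length. So we may minimize over $T^V$, and every local minimum there is global.

### Local structure

For $p\in T$, write $s\sim t$ if $p(s)+p(t)=\mu(s,t)$. Every terminal has a neighbour in this graph. Call $s$ *null* if $s\sim s$, that is, if $p(s)=0$. Independent sets contain no null terminal. Near $p$, the set $T$ agrees with $p+C_p$, where
$$C_p=\{u:\ u(s)=\max_{t\sim s}(-u(t))\text{ for all }s\}.$$

For an independent set $A$ with neighbourhood $\Gamma(A)$, let $e_A$ be $-1$ on $A$, $+1$ on $\Gamma(A)$, and $0$ elsewhere. Call $A$ *closed* if $\Gamma(s)\subseteq\Gamma(A)$ implies $s\in A$. This is equivalent to $e_A\in C_p$. Maximal independent sets are closed, and so are intersections of closed sets.

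Thresholding absolute values writes each $u\in C_p$ as a nonnegative combination of the $e_A$ along a chain of closed sets. Conversely, every such combination lies in $C_p$, because its summands order the coordinates compatibly. Call $p$ *regular* if there is no chain of three nonempty closed sets. If $\dim T\le2$, every $p$ is regular.

At a regular $p$, call the nonempty maximal independent sets *lines*, and the other nonempty closed sets *points*. Incidence is inclusion. Regularity implies that points are pairwise disjoint, terminals in one point have the same neighbours, and two lines share at most one point. There are no triangles, since pairwise collinear points have an independent union.

Let $X_p$ be the resulting poset, ordered as in Section 2. Put $u_0=0$, $u_L=e_L$ for lines, and $u_F=2e_F$ for points. Every $u\in C_p$ has the form
$$u=(a-b)u_L+bu_F,\qquad a\ge b\ge0,\quad F\subset L,$$
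where terms with coefficient zero may be absent. Define its *thresholds* by $u^\xi=F$ for $0\le\xi<b$, $u^\xi=L$ for $b\le\xi<a$, and $u^\xi=0$ for $\xi\ge a$. Then $u=\int_0^\infty u_{u^\xi}\,d\xi$.

A *leg* is a straight line segment in $T$ along which each coordinate has slope $\pm1$ or is identically zero.

**If $\dim T\le2$, any two elements of $T$ are joined by a shortest path consisting of finitely many legs.** To reach a nearby $p+u$ from $p$, move by $au_L$ and then by $b(u_F-u_L)$. These are legs of total length $a+b=\|u\|$. For arbitrary endpoints, apply $r$ to the line segment between them and use compactness.

Consider a leg between regular $p$ and $q$. Its directions at the two ends are $e_L$ and $e_M$ for lines $L,M$, with $M=\Gamma_p(L)$ and $L=\Gamma_q(M)$. Adjacency between $L$ and $M$ is the same at both ends.

For $s\in M$, the set $\{t\in L:t\not\sim s\}$ is closed at $p$ and differs from $L$. So it is empty or a point. The symmetric statement holds at $q$. Hence the nonadjacent pairs form disjoint blocks $F\times\theta F$, where $\theta$ is a **partial bijection** from the points of $L$ to the points of $M$.

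Call a potential $\rho:V\to T$ *subdivided* if each edge has length zero or is mapped to a leg. For $\tau\in\prod_vX_{\rho(v)}$, let $\Psi(\tau)$ be the directional derivative of $D$ at $\rho$ along $u_\tau=(u_{\tau(v)})_v$.

**Lemma 12.** *Let $\dim T\le2$ and let $\rho$ be subdivided. For all sufficiently small $u\in\prod_vC_{\rho(v)}$,*
$$D(\rho+u)-D(\rho)=\int_0^\infty\Psi(u^\xi)\,d\xi.$$
*An edge with end values $y,z$ contributes to $\Psi$ an integer congruent to $|y|+|z|$ modulo 2.*

*Proof.* Stub terms are linear.

Consider an edge of length zero, with displacements $u,u'$. Let $d_p$ be the Hasse distance in $X_p$. Each Hasse step has norm 1, so $\|u-u'\|\le\int d_p(u^\xi,u'^\xi)\,d\xi$.

For the reverse inequality, take a shortest path of legs and subdivide it so that each part lies in the cone of one chain. On $F$ and $L\setminus F$ the displacement is $-(a+b)$ and $-(a-b)$. Hence a part of length $\delta$ changes just one of $a,b$, by $\delta$. It moves the thresholds by one step on a set of measure $\delta$. Thus equality holds, and the edge contributes $d_p(y,z)$.

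Now consider a leg as above. Distances in $T$ satisfy $\|p'-q'\|=\max_t(p'(t)-q'(t))$. So the change in length is
$$\psi(u,u')=\max_{t\in L}(u(t)-u'(t))=\max\{-u(s)-u'(t):s\in M,\ t\in L,\ s\sim t\}.$$
Let $s_1$ maximize $-u$ on $M$, with value $m$. On $L$ we then have $u=m-2k\mathbf1_F$ for some $k\ge0$, where $F$ is the set of non-neighbours of $s_1$ in $L$. Likewise, $u'=m'-2k'\mathbf1_{F'}$ on $M$, using a maximizer $t_1\in L$. Distinguishing $s_1\sim t_1$ from $s_1\not\sim t_1$ gives
$$\psi(u,u')=m+m'-2\min(k,k')\,[\theta F=F'].\tag{6}$$

For $u=u_y$ we have $m=|y|-2|y\wedge L|$ and $k\in\{0,1\}$. Here $k=1$ exactly when $y$ is a line meeting $L$ in a point $F$, or $y$ is a point $F$ of $L$, or $y$ is a point off $L$ collinear with a point $F$ of $L$. Thus $k$ is monotone along a chain, with $F$ fixed. Every term of (6) therefore integrates over thresholds. The parity also follows from (6). ∎

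### The reduction

**Proposition 13.** *Let $\rho$ be an optimal subdivided potential with regular values, under which every stub has positive length. Suppose $\Psi(\sigma)=0$, and $\sigma(v)$ is a point whenever $v$ has odd degree, counting stubs. Suppose also that $\sigma=0$ or $\dim T\le2$. Then there is a half-integral optimal multiflow.*

*Proof.* Delete isolated vertices. Replace each vertex of even degree at least 6 by a wire gadget, keeping its values of $\rho$ and $\sigma$. Multiflows can be routed through the gadgets, so $\rho$ stays optimal.

**The network.** The sites are the values of $\rho$. At a site $p$, let $[s]$ be the point containing the non-null terminal $s$. If there is none, $s$ belongs to a unique line, and we add a new point $[s]$ on that line. Non-null terminals $s,t$ are adjacent exactly when $[s],[t]$ are non-collinear.

Extend this geometry to a quadrangle by the standard free construction. In its incidence graph, repeatedly add pendant vertices, and join each point–line pair at distance at least 5 by a new path of length 3. The girth stays at least 8. Old non-collinear points and old disjoint lines remain so.

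Stubs become terminal edges labelled $[s]$. Edges of length zero become plain edges. Legs become links, whose partial bijections we extend below.

Give $p$ the height $\max_tp(t)$, attained at $t_0$. A leg whose line at $p$ omits $t_0$ leads to a higher site. So all down lines pass through $[t_0]$, and (H) holds.

**Stability.** Fix an optimal multiflow on simple paths. By complementary slackness it saturates all stubs and legs. Along each of its $s$–$t$ paths, $s$ and $t$ are non-null and adjacent at every site. Each link is traversed from a line containing $t$ to a line containing $s$.

Cut such a path at its bent segments, using the labels $[t]$ and $[s]$ in Lemma 4. Each portion is stable provided $[s]$ propagates to a point opposite $[t]$. Whenever the partial bijections define this propagation, they carry $[s]$ to $[s]$ at each site. So none of these finitely many conditions is violated initially.

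Each path uses a given link at most once. Thus, when we match an unmatched point on a link, each condition forbids at most one partner. The lines are countably infinite, so a back-and-forth construction extends all the maps to bijections without violating a condition.

All flow paths are now stable. The network's cost is their weighted sum plus nonnegative multiples of plain edge costs. So the network is stable.

Its cost at $\sigma$ is zero. This is trivial if $\sigma=0$. Otherwise compare it with $\Psi(\sigma)=0$. Stub terms agree, $d\le d_p$ on plain edges, and (1) is at most (6) on links.

**The multiflow.** Theorem 5 splits the doubled network into stable trails. Propagate a label $[s]$ along a trail without failure. We claim that $p(s)$ increases by the length of each edge, and that the current label $\lambda$ lies on every line of $X_p$ containing $s$.

At a link from $(p,L)$ to $(q,M)$, the label is off $L$, so $s\notin L$. As $s$ is non-null, $s\in M$, and its coordinate increases as claimed. The new label lies on $M$. Suppose another line $M'$ of $X_q$ contains $s$, and take $t\in M'\setminus M$. Then $t\in L$ and $t\not\sim s$. So $\lambda$ is collinear with $[t]$ at $p$, and the new label is $\theta[t]=[s]$. This proves the claim.

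On a trail from an $s$-stub to a $t$-stub, the final label is opposite $[t]$. By the claim, $s\sim t$ at the last site. Hence $\mu(s,t)$ equals the length of the trail, stubs included.

A closed trail has no link. Otherwise, cut it at a bent segment if there is one, and at any segment if not. If the lines there are $M$ and then $L$, take $s\in M\setminus L$. By Lemma 4, $[s]$ propagates all the way round. Its coordinate strictly increases, which is impossible.

Give every trail between stubs weight $1/2$, and shorten it to a path. The resulting multiflow has value $D(\rho)$, so it is optimal. ∎

## 8. Proof of Theorem 1

Duality for the original problem gives a potential $\rho_0$ with values in $T$, with $\rho_0(s)(s)=0$ for every $s$, whose total edge length is the optimum $\mathrm{OPT}$. Subdivide the edges of $G$ so that $\rho_0$ is subdivided.

### Part (a)

We must make the stub lengths positive. The argument follows Hirai's treatment of terminals [6].

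Attach $\kappa_s$ stubs labelled $s$ at each terminal $s$. Write $\Psi_\kappa$ for the derivative at $\rho_0$. By Lemma 12, the optimum remains $\mathrm{OPT}$ exactly when $\Psi_\kappa\ge0$.

If $\Psi_\kappa(\sigma)=0$, it suffices to check this inequality on vectors comparable with $\sigma$. Indeed, all thresholds of displacements near $\varepsilon u_\sigma$ are comparable with $\sigma$. So $\rho_0+\varepsilon u_\sigma$ is then a local minimum, and hence a global one.

Consider pairs $(\kappa,\sigma)$ such that $\Psi_\kappa\ge0$, $\Psi_\kappa(\sigma)=0$, and $\kappa_s$ is even unless $\sigma(s)$ is a point. One example is $\kappa_s=\deg(s)$ and $\sigma=0$. Choose a pair minimizing $\sum\kappa_s$. By Lemma 12, $\Psi_\kappa$ is integral everywhere and even above $\sigma$.

For $s$ with $\kappa_s>0$, put $m(\tau)=u_{\tau(s)}(s)\in\{0,1,2\}$. We claim that some zero of $\Psi_\kappa$ has $m>0$. Suppose not.

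- If $\sigma(s)$ is a point, then $m\le1$ on vectors comparable with $\sigma$. We can lower $\kappa_s$ by 1.
- Otherwise $m=0$ below $\sigma$, and above $\sigma$ we have $\Psi_\kappa\ge2$ wherever $m>0$. If some $\tau\ge\sigma$ has $\Psi_\kappa(\tau)=m(\tau)=2$, then $\tau(s)$ is a point. We can lower $\kappa_s$ by 1 and replace $\sigma$ by $\tau$. If there is no such $\tau$, we can lower $\kappa_s$ by 2.

Each case contradicts minimality. Averaging the resulting optimal potentials gives an optimal $\bar\rho\in\mathcal P^V$ under which every stub has positive length.

For $0<\eta\ll\varepsilon\ll1$, put
$$\rho_1=r\big((1-\eta)(\rho_0+\varepsilon u_\sigma)+\eta\bar\rho\big).$$
This potential is optimal. By optimality the retraction changes no length, so all stubs have positive length.

The threshold of $\rho_1-\rho_0$ at $\varepsilon/2$ is $\sigma$. By Lemma 12, $\rho_2=\rho_1+\delta u_\sigma$ lies in $T^V$ and is optimal for all small $\delta>0$. If $\sigma(v)$ is a point at $\rho_0(v)$, it is therefore closed at $\rho_1(v)$. It is still not maximal, since no new adjacencies appear. So it is a point at $\rho_1(v)$.

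Subdivide the edges again so that $\rho_1$ is subdivided. Extend $\rho_2$ to the new vertices without changing its cost. For small $\zeta>0$, the potential $r((1-\zeta)\rho_1+\zeta\rho_2)$ is optimal, and it equals $\rho_1+\zeta\delta u_\sigma$ on the old vertices.

By Lemma 12, the thresholds of its displacement from $\rho_1$ are zeros of the derivative at $\rho_1$. A sufficiently low threshold assigns a point to every vertex of odd degree. Proposition 13 now proves (a).

### Part (b)

For these weights, **every null terminal $s$ has a neighbour in every line.** If $\mu$ is a metric, $p(s)=0$ implies $p=\mu(s,\cdot)$, so $s$ is adjacent to every terminal. If $\mu$ is 0–1, take $t$ with $\mu(s,t)=1$. Then $p(t)=1$, all neighbours of $t$ are null, and $t$ belongs to every line.

Replace each terminal label $s$ by three labels $s^1,s^2,s^3$. For distinct labels put $\mu'(s^i,t^j)=\mu(s,t)+2$. At the vertex $s$, attach $\deg(s)$ stubs with each of its three labels. All degrees are now even.

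Lift $p\in T$ to $p'\in T_{\mu'}$ by $p'(s^i)=p(s)+1$. By the property above, legs lift to legs.

The lifts are regular. A nonempty closed set at $p'$ consists of all copies of a closed set $A$ at $p$, together with at most one copy of a null terminal. Score $0$, $1$ or $2$ according as $A$ is empty, a point or a line, and add 1 if the extra copy is present. The score increases strictly along chains. It lies in $\{1,2\}$ by the property above.

Take an optimal $\mu$-multiflow and spread its ends evenly over the three labels. Saturate the remaining stubs by joining the three labels of each terminal to one another in equal amounts. This gives $\mu'$-value $\mathrm{OPT}+3\sum_s\deg(s)$, which is the cost of the lifted potential $\rho_0'$. So $\rho_0'$ is optimal, and every stub has length 1.

Proposition 13 with $\sigma=0$ gives a half-integral multiflow of this $\mu'$-value. The added reward is at most the number of stubs, so its $\mu$-value is at least $\mathrm{OPT}$. This proves (b). ∎
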